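\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,cite,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{defn}{Definition}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Cond}{\mathrm{Cond}}
\newcommand{\rms}[1]{\llbracket #1\rrbracket}
\allowdisplaybreaks

\begin{document}

\title{Point-to-Point and Distributed Privacy Amplification against Quantum Side Information\\ with Optimal Seed Length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the amount of public randomness needed for privacy amplification against a quantum adversary. We construct explicit quantum-proof strong extractors that output any constant fraction of the min-entropy of an $n$-bit source, with error $\epsilon$, from a seed of $O(\log(n/\epsilon))$ bits. This seed length is optimal up to a constant factor. The result holds whenever the min-entropy exceeds $\log(n/\epsilon)$ by a polylogarithmic factor in $n$. In this generality, the best previous seed length was $O(\log^2(n/\epsilon)\log n)$. For an arbitrary number of transmitters holding correlated sources, we then show that local seeds of the same length achieve the whole region of the distributed leftover hash lemma, up to an arbitrarily small fraction of each output. The main tool is a procedure that splits a source into two blocks, both with high entropy. It uses restrictions of bivariate polynomials to random lines, and tolerates the failure of half of its steps.
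\end{abstract}

\section{Introduction}

Privacy amplification turns a partially secret string into a nearly uniform key with the help of a public random seed. Two-universal hashing does this even when the adversary holds a quantum system \cite{renner}. For private communication over quantum multiple-access channels, Chou \cite{chou} proved a distributed leftover hash lemma, in which several transmitters hash correlated strings separately and the outputs are jointly secret. The seeds there are as long as the strings. In the conclusion of \cite{chou}, Chou raised the question of shortening them, and proposed almost two-universal hashing for this purpose. In this paper, we determine the necessary seed length up to a constant factor.

This question was open already for one transmitter. Consider an $n$-bit source with min-entropy $k$, an output of $m$ bits, and an error $\epsilon$. The seed must have $\log(n-k)+2\log(1/\epsilon)-O(1)$ bits \cite{rt}. Without quantum side information, $O(\log(n/\epsilon))$ bits suffice for an explicit construction with $m=\Omega(k)$ \cite{guv}. A classical extractor can fail against a quantum adversary \cite{gkkrw}, however, and the known generic transfer results need a short output or a small entropy deficiency \cite{kt,bfs}.

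The known quantum-proof constructions have the following seed lengths. Almost two-universal hashing uses $O(m+\log(n/\epsilon))$ bits \cite{tssr}, and related hash families are given in \cite{ht}. Trevisan's extractor uses $O(\log^2(n/\epsilon)\log m)$ bits \cite{dpvr}. It can be run with $O(\log n)$ bits if $k=n^{\Omega(1)}$, $m=k^{1-\Omega(1)}$, and $\epsilon$ is inverse polynomial. Ben-Aroya and Ta-Shma \cite{bt} obtained a logarithmic seed and a linear output for entropy rates above $1/2$. Chung, Cohen, Vidick, and Wu \cite{ccvw} treated sources of high entropy rate, and announced the seed length $O(\log(n/\epsilon))$ for general $k$ through a claim that classical condensers are automatically quantum-proof. Their manuscript was withdrawn because of an error. To our knowledge, the general statement has remained open.

With several transmitters there is a second difficulty: the min-entropies of overlapping sets of systems cannot in general be smoothed simultaneously \cite{df,collins}. Colomer and Winter \cite{cw} and Cheng, Gao, and Berta \cite{cgb} avoid simultaneous smoothing by a telescoping expansion. Their estimates rest on second moments, and do not yield logarithmic seeds for long outputs.

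Our construction follows a classical plan \cite{nz,nt}. Suppose that a function $Z$ of the source $X$ has high entropy, and that $X$ still has high entropy given $Z$. A short seed then extracts a longer seed from $X$, and the longer seed can be used on $Z$. The problem is to find a short list of candidates for $Z$.

As in repeated condensing \cite{rsw,lrvw}, each of our steps either finds a suitable $Z$ or shortens the source. A step uses few random bits, so it fails too often for a plain composition of steps to reach a small error. Classically, one could reduce the error by repetitions with correlated seeds \cite{rrv}, but the analysis of such repetitions intersects events, which here become non-commuting projectors. Instead, we run all levels of the composition at every step and append the results. A failed step then only delays the process. To follow the process against a quantum adversary, we reduce to side information dominated by the fully mixed state, for which projections preserve lower bounds on entropy.

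Our contributions are the following. (i) We construct quantum-proof extractors with seed length $O(\log(n/\epsilon))$ and output length $(1-\alpha)k$, for any constant $\alpha>0$. (ii) We prove a distributed version with the same seed length, in which each min-entropy is smoothed separately. It uses the point-to-point extractors as black boxes. (iii) We establish two tools that may be useful elsewhere: a reduction to flat side information, and a lemma on accumulating entropy over independent seeds.

Section \ref{sec:ps} defines the problem and Section \ref{sec:main} states the results. Section \ref{sec:prelim} develops the tools, and Section \ref{sec:split} gives the splitting procedure. The two theorems are proved in Sections \ref{sec:th1} and \ref{sec:th2}. Section \ref{sec:concl} discusses what remains open.

\section{Notation}

Logarithms are in base two, $[n]\triangleq\{1,\dots,n\}$, and Hilbert spaces are finite-dimensional. The trace, Hilbert--Schmidt, and operator norms are $\|\cdot\|_1$, $\|\cdot\|_2$, and $\|\cdot\|_\infty$. In operator inequalities, a scalar stands for that multiple of the identity. For a Hermitian $A$, we write $\mathbf 1[A>a]$ for its spectral projector on $(a,\infty)$.

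Distinct seeds are independent and uniform. For a nonnegative function $A$ of some seeds, define $\rms{A}\triangleq(\mathbb E A^2)^{1/2}$, which satisfies the triangle inequality. The letters $C$ and $c$ denote positive absolute constants whose values may change. Strings are padded with zeros when needed, and we omit roundings that have no effect. A function is \emph{explicit} if it is computable in time polynomial in $n$ and $\log(1/\epsilon)$.

\section{Problem Statement}\label{sec:ps}

Let $\rho_{XE}=\sum_x|x\rangle\langle x|\otimes\rho_x$ be a classical-quantum state of trace at most one. Recall that $H_{\min}(X|E)\geq k$ if there is $\sigma\geq0$ with $\Tr\sigma\leq1$ and $\rho_x\leq2^{-k}\sigma$ for all $x$. We denote by $H^\delta_{\min}$ the min-entropy smoothed in purified distance, and by $u_m$ the fully mixed state on $m$ bits. The dimension of $E$ is arbitrary.

\begin{defn}
A function $\Ext:\{0,1\}^n\times\{0,1\}^\nu\to\{0,1\}^m$ is a (quantum-proof, strong) \emph{$(k,\epsilon)$-extractor} with seed length $\nu$ if $H_{\min}(X|E)\geq k$ implies
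\[
\mathbb E_y\|\rho_{\Ext(X,y)E}-u_m\otimes\rho_E\|_1\leq\epsilon .
\]
\end{defn}

\begin{defn}
Let $\mathcal L\triangleq[L]$, and let $\rho_{X_{\mathcal L}E}$ be a normalized classical-quantum state with $X_l\in\{0,1\}^n$. In \emph{distributed privacy amplification}, Transmitter $l$ draws its own public seed $y_l$ and outputs $K_l\triangleq F_l(X_l,y_l)\in\{0,1\}^{m_l}$. For $\mathcal S\subseteq\mathcal L$, let $X_{\mathcal S}\triangleq(X_l)_{l\in\mathcal S}$ and $m_{\mathcal S}\triangleq\sum_{l\in\mathcal S}m_l$. The \emph{error} is
\[
\mathbb E_{y_{\mathcal L}}\|\rho_{K_{\mathcal L}E}-u_{m_{\mathcal L}}\otimes\rho_E\|_1 .
\]
\end{defn}

\section{Main results}\label{sec:main}

We begin with one transmitter.

\begin{thm}\label{th1}
There is an absolute constant $C$, and for every $\alpha\in(0,1)$ a constant $C_\alpha$, such that the following holds. Let $n\geq2$, $\epsilon\in(0,1/2)$, and
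\[
C_\alpha\log(n/\epsilon)\log^Cn\leq k\leq n .
\]
Then there is an explicit $(k,\epsilon)$-extractor on $n$ bits with output length at least $(1-\alpha)k$ and seed length at most $C_\alpha\log(n/\epsilon)$.
\end{thm}
\begin{proof}
The proof occupies Sections \ref{sec:split} and \ref{sec:th1}.
\end{proof}

By \cite{rt}, this seed length is optimal up to a constant factor whenever $n-k\geq n^{\Omega(1)}$, even without side information. The next theorem treats any number of transmitters.

\begin{thm}\label{th2}
Let $\alpha\in(0,1)$, $n\geq2$, $\epsilon\in(0,1/2)$, and $m_1,\dots,m_L\in[n]$. Set $\Delta\triangleq C'_\alpha\log(n/\epsilon)\log^Cn$, where $C'_\alpha$ depends only on $\alpha$. There are explicit functions $F_1,\dots,F_L$, each with seed length at most $C'_\alpha\log(n/\epsilon)$, whose error is at most $3^{L+1}(\delta+\epsilon)$ for every state and every $\delta\geq0$ such that
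\[
(1+\alpha)m_{\mathcal S}+L\Delta\leq H_{\min}^\delta(X_{\mathcal S}|E),\quad\forall\,\emptyset\neq\mathcal S\subseteq\mathcal L .
\]
\end{thm}
\begin{proof}
The proof is in Section \ref{sec:th2}.
\end{proof}

For product states, we recover the rates of \cite[Lemma 3]{chou} with logarithmic seeds.

\begin{cor}
Fix a classical-quantum state $\rho_{X_{\mathcal L}E}$, and rates such that $\sum_{l\in\mathcal S}R_l<H(X_{\mathcal S}|E)_\rho$ for all nonempty $\mathcal S\subseteq\mathcal L$, where $H$ is the von Neumann entropy. For large $n$ and $2^{-n/\log^Cn}\leq\epsilon<1/2$, the transmitters can obtain $(nR_l)_{l\in\mathcal L}$ bits from $\rho_{X_{\mathcal L}E}^{\otimes n}$ with error $\epsilon$ and seeds of length $O(\log(n/\epsilon))$.
\end{cor}
\begin{proof}
The smooth min-entropies are at least $nH(X_{\mathcal S}|E)_\rho-O(\sqrt{n\log(1/\delta)})$ \cite{tcr}. Apply Theorem~\ref{th2} with $\alpha$ small and with both error parameters equal to $3^{-L-2}\epsilon$.
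\end{proof}

\section{Preliminary results}\label{sec:prelim}

\subsection{Smoothing in vector form}

We will decompose states into superpositions, so we work with purifications. A \emph{source} is a family $\psi=(\psi_x)_x$ of matrices with rows indexed by a basis of $E$. It represents the state with $\rho_x=\psi_x\psi_x^\dagger$. Sources of a given format form a Hilbert space, with $\|\psi\|^2=\sum_x\|\psi_x\|_2^2$. In all hypotheses, sources are assumed to satisfy $\|\psi\|\leq1$.

A \emph{variable} $V$ is a function of $x$, and its \emph{marginals} are $\rho_v\triangleq\sum_{x:V(x)=v}\rho_x$. An operator \emph{controlled by $V$} is a family $T=(T_v)_v$ of operators on $E$, acting as $(T\psi)_x=T_{V(x)}\psi_x$. From now on, $H(V)$ abbreviates $H_{\min}(V|E)$. Define
\[
\delta_h(V)_\psi\triangleq\min\{\|\psi-\phi\|:H(V)_\phi\geq h\}.
\]
For a second variable $Z$, the quantities $H(V|Z)$ and $\delta_h(V|Z)$ refer to the source $(\psi_x\otimes|Z(x)\rangle)_x$, in which $Z$ is added to the side information.

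\begin{lem}\label{lem:basic}
The following properties hold.
\begin{enumerate}[(i)]
\item We have $\delta_h(V)_\psi\leq\|\psi\|$, and the minimizer satisfies $\|\phi\|\leq\|\psi\|$. For a sum of $N$ sources,
\[
\delta_{h-2\log N}(V)_{\psi^1+\dots+\psi^N}\leq\textstyle\sum_i\delta_h(V)_{\psi^i}.
\]
\item $\delta_h(V)$ depends only on $\rho_{VE}$. It changes by at most $\|\rho_{VE}-\rho'_{VE}\|_1^{1/2}$ if $\rho_{VE}$ is replaced by $\rho'_{VE}$. It does not increase if $V$ is refined, if part of $E$ is discarded, or if the marginals of $V$ are decreased.
\item If $Z$ has $\ell$ bits, then $\delta_{h-\ell}(V|Z)\leq\delta_h(V)$.
\item If the $T_v$ are projectors with $\sum_vT_v\leq2^g$, then $\|T\psi\|\leq\delta_h(V)_\psi+2^{(g-h)/2}$.
\item Suppose that $\rms{\delta_h(V)}\leq\epsilon$ for all sources that satisfy certain lower bounds on min-entropies. If $\psi$ satisfies these bounds with a margin of $2\log(1/\gamma)$, then $\rms{\delta_h(V)_\psi}\leq\epsilon\|\psi\|+\gamma$.
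\end{enumerate}
\end{lem}
\begin{proof}
The proof is in Appendix \ref{app:basic}.
\end{proof}

\begin{defn}
A function $\Cond(x,y)$ is a \emph{$(k\to h,\epsilon)$-condenser} if $\rms{\delta_h(\Cond(X,y))}\leq\epsilon$ for every source with $H(X)\geq k$.
\end{defn}

We use four consequences of Lemma \ref{lem:basic} without further comment.
\begin{itemize}
\item A $(k,\epsilon)$-extractor with output length $m$ is a $(k\to m,\sqrt\epsilon)$-condenser.
\item Errors add when condensers are composed.
\item A $(k,\epsilon)$-extractor applied to a variable $V$ has error at most $\epsilon+4\delta_k(V)$. Indeed, the states of $\psi$ and $\phi$ are within $2\|\psi-\phi\|$ in trace norm.
\item A $(k,\epsilon)$-extractor can be applied repeatedly with fresh seeds, as long as $H(X)$ exceeds the number of bits already output by at least $k$. The outputs are jointly close to uniform, and the errors add.
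\end{itemize}

\subsection{Reduction to flat side information}

Let $D\triangleq\dim E$. We call a source \emph{flat} if $\rho_E\leq1/D$. We write $H^\flat(V)\geq h$ if $\rho_v\leq2^{-h}/D$ for all $v$. This implies $H(V)\geq h$. Unlike the latter bound, it is preserved by every contraction controlled by $V$ or by a function of $V$.

\begin{lem}[Flattening]\label{lem:flat}
Let $\psi$ be a source with $H(V_1)\geq k_1$ and $H(V_2)\geq k_2$. There are flat sources $\psi^j$ with $H^\flat(V_1)\geq k_1$ and $H^\flat(V_2)\geq k_2$, and weights $w_j>0$ with
\[
\textstyle\sum_jw_j\leq6,\qquad\sum_jw_j\|\psi^j\|^2=\|\psi\|^2,
\]
such that for every variable $Z$, every $h$, and every $\gamma\in(0,1)$,
\[
\delta_{h-4\log(1/\gamma)-3}(Z)_\psi\leq\Big(\sum_jw_j\,\delta_h(Z)_{\psi^j}^2\Big)^{1/2}+4\gamma .
\]
\end{lem}
\begin{proof}
The proof is in Appendix \ref{app:flat}.
\end{proof}

The sources $\psi^j$ do not depend on $Z$. Hence, if $Z$ depends on seeds and $\rms{\delta_h(Z)_{\psi^j}}\leq e\|\psi^j\|+A$ for all $j$, then
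\begin{equation}\label{eq:flat}
\rms{\delta_{h-4\log(1/\gamma)-3}(Z)_\psi}\leq e\|\psi\|+\sqrt6A+4\gamma .
\end{equation}

\subsection{Accumulating entropy over independent seeds}

The next lemma shows that concatenating short outputs makes the error decrease exponentially.

\begin{lem}[Accumulation]\label{lem:acc}
Let $V$ be a variable. For $i\in[t]$, let $Z_i\in\{0,1\}^\ell$ be a function of $X$ and of its own seed. Assume that $t\ell\leq k/4$, $\eta\leq1/64$, and $64\log(1/\eta)\leq g\leq\ell$. Suppose that $\rms{\delta_g(Z_i)}\leq\eta$ for all $i$ and all sources with $H(V)\geq k/2$. Then every source with $H(V)\geq k$ satisfies
\[
\rms{\delta_{tg/8}(Z_1\cdots Z_t)}\leq12\eta^{t/4}.
\]
\end{lem}
\begin{proof}
The proof is in Appendix \ref{app:acc}.
\end{proof}

\subsection{Merging a few rows}

We next combine a few strings, one of which has full entropy, into a string of constant entropy rate. The use of the Hadamard code for merging comes from \cite{lrvw}. Here we take a short sample of every position of the codeword, which gives a small error.

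\begin{lem}[Merging]\label{lem:merge}
Let $d\geq4^r$ and $m\geq Cd$. There is an explicit function $G$ of $V_1,\dots,V_r\in\{0,1\}^m$, with seed length $O(d)$ and output length at most $m/8$, such that $\rms{\delta_{m/4096}(G)}\leq2^{-d}$ whenever $H(V_i)\geq m$ for some $i$.
\end{lem}
\begin{proof}
The proof is in Appendix \ref{app:merge}.
\end{proof}

\section{Splitting a source with a short seed}\label{sec:split}

We say that a variable $Z$ \emph{splits} a source at level $\kappa$ if $H(Z)\geq\kappa$ and $H(X|Z)\geq\kappa$. The following proposition is the core of the paper. It allows us to assume that the source is split by one of a few candidates.

\begin{prop}\label{prop:split}
Let $B$ be larger than an absolute constant, let $d\geq\log B$, and let $Cd\log^4B\leq k\leq n\leq Bk$. There are $r\leq\log^7B$ explicit functions $Z_1,\dots,Z_r$ of $X\in\{0,1\}^n$ and of a common seed $y$ of length $O(d)$, each with at most $2n$ output bits, with the following property.

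Let $G$ be a function of $X$, $y$, and a further seed $y'$. Suppose that for every fixed $y$, every $i$, and every source split by $Z_i$ at level $k/6$, we have $\rms{\delta_h(G)}\leq\epsilon$, where the average is over $y'$. Then $G$ is a $(k\to h-Cd\log B,\ r\epsilon+2^{-d})$-condenser.
\end{prop}

\subsection{Construction}

Set $\kappa\triangleq k/5$ and
\begin{gather*}
J\triangleq\Big\lceil\frac{\log B}{\log\log B}\Big\rceil,\quad t\triangleq2J,\quad a\triangleq4t\lceil\log B\rceil,\\
b\triangleq a^2,\quad s\triangleq\lceil C_0d/J\rceil,\quad q\triangleq2^s .
\end{gather*}
Since $d/J=\Omega(\log\log B)$, we can choose the constant $C_0$ so that $q\geq a$ and $\eta\triangleq3bq^{-1/6}$ satisfies
\begin{equation}\label{eq:eta}
\eta\leq1/t,\qquad2^t\eta^{J+1}\leq2^{-d-1}.
\end{equation}

\textbf{Step 1}: We define two operations on a string $U$ of length $N$. Regard $U$ as the coefficients of a polynomial $f_U$ in two variables, of degree less than $a$ in each, with coefficients in $\mathbb F_q^{\lceil N/(bs)\rceil}$. Fix an $a\times a$ grid $\{g_1,\dots,g_b\}\subseteq\mathbb F_q^2$. A \emph{local seed} consists of a pair $\Gamma=(p_0,p_1)\in(\mathbb F_q^2)^2$ and a shift $p_2\in\mathbb F_q^2$.
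\begin{itemize}
\item The \emph{restriction} $U_\Gamma$ is the univariate polynomial $\zeta\mapsto f_U(p_0+\zeta p_1)$. Its degree is less than $2a$, so it has at most $2N/a+2as$ bits.
\item For $i\in[b]$, the \emph{prefix} $U_{[i]}$ is $(f_U(p_2+g_1),\dots,f_U(p_2+g_i))$. The last prefix $U_{[b]}$ determines $U$.
\end{itemize}

\textbf{Step 2}: We maintain strings $U_j^\tau$ at levels $0\leq j\leq J$ and times $0\leq\tau\leq t$. Let $U_0^\tau\triangleq X$, and let $U_j^0$ be empty for $j\geq1$. At time $\tau+1$, draw one local seed and use it at all levels:
\[
U_{j+1}^{\tau+1}\triangleq\big(U_{j+1}^\tau,\ (U_j^\tau)_{\Gamma}\big),\qquad 0\leq j<J.
\]
The seed $y$ consists of the $t$ local seeds, and has $6st=O(d)$ bits.

Pad the strings of level $j$ to their final length $N_j$. Then $N_{j+1}\leq N_j/(2\log B)+2tas$, so that
\[
N_j\leq n(2\log B)^{-j}+4tas .
\]
Since $(\log B)^J\geq B$ and $k\geq Cd\log^4B$, we have $N_j\leq n$ for all $j$, and
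\begin{equation}\label{eq:last}
N_J\leq\kappa/2 .
\end{equation}

\textbf{Step 3}: The candidates $Z_1,\dots,Z_r$ are the prefixes of $U_j^\tau$ for the local seed of time $\tau+1$, for all $\tau<t$ and $j<J$. Thus $r=tJb\leq\log^7B$, and each candidate has at most $n+bs\leq2n$ bits.

\subsection{Analysis of the construction}

\subsubsection{One step}
We show that either the restriction keeps entropy $\kappa$, or some prefix splits the source. Classically, the reason is as follows. If the restriction to a random line has low entropy, then so does the value at a random point. The entropy of the prefixes then grows by small increments, and cannot jump over the interval $[\kappa,4\kappa]$.

\begin{lem}\label{lem:step}
Let $\psi$ be a flat source with $H^\flat(X)\geq5\kappa$, and let $U$ be a variable with $H^\flat(U)\geq\kappa$. For each local seed there is a decomposition
\[
\psi=\psi'+\sum_{i=1}^b(\chi_i+\xi_i)
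\]
in which every term has norm at most $\|\psi\|$ and satisfies $H(X)\geq5\kappa$ and $H(U)\geq\kappa$. Moreover:
\begin{enumerate}[(i)]
\item $H(U_\Gamma)\geq\kappa$ for $\psi'$;
\item $U_{[i]}$ splits $\chi_i$ at level $\kappa$;
\item $\rms{\|\xi_i\|}\leq3q^{-1/6}\|\psi\|+q2^{-\kappa/4}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\lambda\triangleq2^{-\kappa}/D$ and $\lambda'\triangleq2^{-4\kappa}/D$.

\emph{The decomposition.} For each value $z$ of $U_\Gamma$, let $S_{\Gamma,z}\triangleq\mathbf 1[\rho_z>\lambda]$. By flatness,
\begin{equation}\label{eq:S}
\textstyle\sum_zS_{\Gamma,z}\leq\rho_E/\lambda\leq2^\kappa .
\end{equation}
Set $\psi'\triangleq(1-S_\Gamma)\psi$, which satisfies (i), and $\omega_1\triangleq S_\Gamma\psi$.

Given $\omega_i$, consider its marginals for the variable $U_{[i]}$. Let $Q_i$, $Q_i'$, and $Q_i''$ be their spectral projectors on $(\lambda,\infty)$, $(\lambda',\lambda]$, and $[0,\lambda']$. Define
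\[
\omega_{i+1}\triangleq Q_i\omega_i,\qquad\chi_i\triangleq Q_i'\omega_i,\qquad\xi_i\triangleq Q_i''\omega_i .
\]
All these projectors are controlled by functions of $U$, so they preserve the bounds on $H^\flat(X)$ and $H^\flat(U)$. Since $U_{[b]}$ determines $U$, it follows that $Q_b=0$. This proves the decomposition.

\emph{Proof of (ii).} The marginals of $U_{[i]}$ for $\chi_i$ are at most $\lambda$, so $H(U_{[i]})\geq\kappa$. The marginals of $X$ for $\chi_i$ satisfy $\rho_x\leq2^{-5\kappa}D^{-1}Q'_{i,v}$, where $v=U_{[i]}(x)$. Also, $\sum_v\Tr Q'_{i,v}\leq1/\lambda'=2^{4\kappa}D$. Hence $H(X|U_{[i]})\geq\kappa$.

\emph{Proof of (iii).} We first define projectors attached to points. For $p\in\mathbb F_q^2$ and a possible value $v$ of $f_U(p)$, let
\[
A_{p,v}\triangleq\sum_{(\Gamma,\zeta):\,p_0+\zeta p_1=p}\ \sum_{z:\,z(\zeta)=v}S_{\Gamma,z},
\]
and $P_{p,v}\triangleq\mathbf 1[A_{p,v}>1/q]$. The outer sum has $q^3$ terms, so \eqref{eq:S} gives
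\begin{equation}\label{eq:P}
\textstyle\sum_vP_{p,v}\leq q^42^\kappa .
\end{equation}
Let $P_p$ be the corresponding operator controlled by $f_U(p)$. If $p$ lies on the line $\Gamma$, then $S_\Gamma\leq A_p$ as operators controlled by $U$. Therefore
\begin{equation}\label{eq:SP}
\|S_\Gamma(1-P_p)\|_\infty\leq q^{-1/2}.
\end{equation}

Let $M$ be the average of $1-P_p$ over $p\in\mathbb F_q^2$. Let $M_\Gamma$ be its average over the $q$ points $p_0+\zeta p_1$. These points are uniform and pairwise independent, so for every fixed vector $\upsilon$,
\[
\rms{\|(M-M_\Gamma)\upsilon\|}\leq q^{-1/2}\|\upsilon\| .
\]
By \eqref{eq:SP}, we also have $\|S_\Gamma M_\Gamma\|_\infty\leq q^{-1/2}$.

Set $\Pi\triangleq\mathbf 1[M>q^{-1/3}]$ and $\phi\triangleq(1-\Pi)\psi$. Neither depends on the local seed. We can write $\Pi\psi=M\upsilon$ with $\|\upsilon\|\leq q^{1/3}\|\psi\|$. The last two estimates then give
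\begin{equation}\label{eq:t1}
\rms{\|S_\Gamma\Pi\psi\|}\leq2q^{-1/6}\|\psi\| .
\end{equation}
The point $p\triangleq p_2+g_i$ is uniform, so
\begin{equation}\label{eq:t2}
\rms{\|(1-P_p)\phi\|}=\langle\phi,M\phi\rangle^{1/2}\leq q^{-1/6}\|\psi\| .
\end{equation}

Now fix the local seed. Let $R\triangleq Q_{i-1}\cdots Q_1$, with $R=1$ if $i=1$. This is a contraction controlled by $U_{[i-1]}$, whose values we denote by $w$. The ranks of the projectors $Q_{i-1,w}$ sum to at most $1/\lambda$. Hence $\sum_w\|R_w\|_2^2\leq2^\kappa D$, which is also true for $i=1$.

The marginals $\rho''_{w,v}$ of $\xi_i$ for $U_{[i]}=(U_{[i-1]},f_U(p))$ are at most $\lambda'$. In the first line below, we sum over all values $z$ of $U_\Gamma$, which only adds nonnegative terms. Using \eqref{eq:S} and \eqref{eq:P}, we obtain
\begin{align}
\|P_pS_\Gamma R^\dagger\xi_i\|^2
&\leq\sum_{w,v,z}\Tr\big[\rho''_{w,v}R_wS_{\Gamma,z}P_{p,v}S_{\Gamma,z}R_w^\dagger\big]\nonumber\\
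&\leq\lambda'\cdot q^42^\kappa\cdot2^\kappa\cdot2^\kappa D=q^42^{-\kappa}.\label{eq:t3}
\end{align}

Finally, $\|\xi_i\|^2=\langle\xi_i,\omega_i\rangle$, and
\[
\omega_i=RS_\Gamma\big(\Pi\psi+(1-P_p)\phi+P_p\phi\big).
\]
Let $e\triangleq\|S_\Gamma\Pi\psi\|+\|(1-P_p)\phi\|$. By the Cauchy--Schwarz inequality and \eqref{eq:t3},
\[
\|\xi_i\|^2\leq e\|\xi_i\|+q^22^{-\kappa/2}.
\]
Thus $\|\xi_i\|\leq e+q2^{-\kappa/4}$, and (iii) follows from \eqref{eq:t1} and \eqref{eq:t2}.
\end{proof}

Note that the threshold $\kappa$ is the same before and after the step. Note also that the error terms $\xi_i$ keep both entropy bounds, so the step can be tried again on them.

\subsubsection{Proof of Proposition \ref{prop:split}}
Let $\gamma\triangleq2^{-d-1}(14b)^{-t}$. Since $t\log b=O(\log B)$, we have $\log(1/\gamma)=O(d)$. The lower bound on $k$ thus ensures that $q2^{-\kappa/4}\leq\gamma$ and $\kappa\geq k/6+2\log(1/\gamma)$. Define
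\begin{align*}
h_\tau&\triangleq h-(t-\tau)\big(4\log(1/\gamma)+3+2\log(2b+1)\big),\\
A_\tau&\triangleq(14b)^{t-\tau}\gamma .
\end{align*}
Let $e(\tau,J)\triangleq0$, and $e(t,j)\triangleq1$ for $j<J$. For $\tau<t$ and $j<J$, let
\[
e(\tau,j)\triangleq\min\{1,\ e(\tau+1,j+1)+\eta\,e(\tau+1,j)+b\epsilon\}.
\]

We claim the following. Fix the first $\tau$ local seeds, and let $\psi$ be a source with $H(X)\geq k$ and $H(U_j^\tau)\geq\kappa$. Then, averaging over all remaining seeds,
\begin{equation}\label{eq:ind}
\rms{\delta_{h_\tau}(G)_\psi}\leq e(\tau,j)\|\psi\|+A_\tau .
\end{equation}

If $j=J$, then \eqref{eq:last} gives $\|\psi\|^2\leq2^{N_J-\kappa}\leq\gamma^2$, and \eqref{eq:ind} holds. If $\tau=t$ and $j<J$, it holds by Lemma \ref{lem:basic}(i).

For the other cases we use downward induction on $\tau$. Apply Lemma \ref{lem:flat} to the variables $X$ and $U_j^\tau$, and let $\widetilde\psi$ be one of the resulting flat sources. Decompose it by Lemma \ref{lem:step}, with $U=U_j^\tau$ and the local seed of time $\tau+1$.
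\begin{itemize}
\item The variable $U_{j+1}^{\tau+1}$ contains $U_\Gamma$. So the claim for $(\tau+1,j+1)$ applies to $\psi'$.
\item The variable $U_j^{\tau+1}$ contains $U$. So the claim for $(\tau+1,j)$ applies to each $\xi_i$.
\item Each $\chi_i$ is split by a candidate. The hypothesis on $G$ and Lemma \ref{lem:basic}(v) give $\rms{\delta_h(G)_{\chi_i}}\leq\epsilon\|\widetilde\psi\|+\gamma$.
\end{itemize}
We add these $2b+1$ contributions with Lemma \ref{lem:basic}(i), and use Lemma \ref{lem:step}(iii). This gives
\[
\rms{\delta_{h_{\tau+1}-2\log(2b+1)}(G)_{\widetilde\psi}}\leq e(\tau,j)\|\widetilde\psi\|+4bA_{\tau+1}.
\]
Since $4\sqrt6\,bA_{\tau+1}+4\gamma\leq A_\tau$, inequality \eqref{eq:flat} yields \eqref{eq:ind}.

It remains to bound $e(0,0)$ by unrolling its recursion. A path that reaches time $t=2J$ at a level below $J$ has collected at least $J+1$ factors $\eta$. Hence, by \eqref{eq:eta},
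\[
e(0,0)\leq2^t\eta^{J+1}+tb\epsilon(1+\eta)^t\leq2^{-d-1}+r\epsilon .
\]
We have $A_0=2^{-d-1}$ and $h_0\geq h-Cd\log B$. The proposition is therefore the case $\tau=j=0$ of \eqref{eq:ind}. \hfill$\blacksquare$

\section{Proof of Theorem \ref{th1}}\label{sec:th1}

We may assume that $n$ is large, since hashing \cite{tssr} covers bounded $n$. The known extractors that we use are stated in Lemmas \ref{lem:hash} and \ref{lem:trev} of Appendix \ref{app:known}.

\subsection{Drawing a seed from the source}

\begin{lem}\label{lem:self}
Let $\Ext_1$ have seed length $\nu_0$ and output length $\nu-\nu_0$. Define $W\triangleq(w,\Ext_1(X,w))\in\{0,1\}^\nu$.
\begin{enumerate}[(i)]
\item In the setting of Proposition \ref{prop:split}, suppose that $\Ext_1$ is a $(k/6,\epsilon^2)$-extractor. Let $\Cond$ be a $(k/6\to h,\epsilon)$-condenser on $2n$ bits with seed length $\nu$, and let $V_i\triangleq\Cond(Z_i,W)$. Then $\rms{\delta_h(V_i)}\leq2\epsilon$ for every source split by $Z_i$ at level $k/6$. Consequently, $(V_1,\dots,V_r)$ is a $(k\to h-Cd\log B,\ 2r\epsilon+2^{-d})$-condenser with seed length $\nu_0+O(d)$.
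\item Suppose that $\Ext_1$ is a $(k/2,\epsilon)$-extractor. Let $Z$ be the output of a $(k\to h,\epsilon)$-condenser with at most $k/2$ output bits, and let $\Ext_2$ be an $(h,\epsilon_2)$-extractor with seed length $\nu$. Then $\Ext_2(Z,W)$ is a $(k,\epsilon_2+5\epsilon)$-extractor. Its seed consists of $w$ and the seed of the condenser.
\end{enumerate}
\end{lem}

\begin{proof}
Call \emph{ideal} the state in which $\Ext_1(X,w)$ is replaced by a uniform string independent of everything else.

For (i), fix $y$. Since $H(X|Z_i)\geq k/6$, the real and ideal states of $(W,Z_i,E)$ are within $\epsilon^2$ in trace norm, on average over $w$. Since $H(Z_i)\geq k/6$, the ideal state satisfies $\rms{\delta_h(V_i)}\leq\epsilon$. This holds even if $W$ is added to $E$, by taking the direct sum of the approximations for the different values of $W$. Lemma \ref{lem:basic}(ii) gives the first claim. The second follows from Proposition \ref{prop:split}, because $(V_1,\dots,V_r)$ refines $V_i$.

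For (ii), we have $H(X|Z)\geq k/2$, so passing to the ideal state costs $\epsilon$. In the ideal state, $\Ext_2$ has error at most $\epsilon_2+4\epsilon$.
\end{proof}

\subsection{From a short output to a long output}

Call a function $k_0(n)$ \emph{admissible} if, for large $n$, there is an explicit $(k_0(n),n^{-4})$-extractor on $n$ bits with seed length $O(\log n)$ and output length $\log^4n$. We refer to it as the \emph{short extractor}.

\begin{prop}\label{prop:lift}
Let $k_0$ be admissible, $\epsilon\in(0,1/2)$, and
\[
(k_0(n)+\log(n/\epsilon))\log^Cn\leq k\leq n.
\]
Then, for large $n$, there is an explicit $(k,\epsilon)$-extractor on $n$ bits with seed length $O(\log(n/\epsilon))$ and output length $ck$.
\end{prop}

\begin{proof}
\textbf{Step 1}: We condense to a constant rate with error $1/n$.

Consider Lemma \ref{lem:self}(i) with $d=2\log n$ and error parameter $n^{-2}$. Take the short extractor for $\Ext_1$. For $\Cond$, take the extractor of Lemma \ref{lem:trev}(i), with output length $k/12$ and seed length $O(\log^3n)$. This turns a string of length at most $Bk$ and entropy $k$ into a string of entropy $k'=k/24$ and length at most $(2\log^7B)k'$.

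Apply this transformation twice, starting from $B=n$. We skip an application if it would lengthen the string, so the length never exceeds $n$. The ratio of length to entropy is then $B=O((\log\log n)^7)$.

In a third application, the number of rows is $r=O((\log\log\log n)^7)$, so $4^r\leq d$. This time, let $G$ be the function of Lemma \ref{lem:merge} applied to the rows $V_1,\dots,V_r$. By Lemmas \ref{lem:self}(i) and \ref{lem:merge}, $G$ satisfies the hypothesis of Proposition \ref{prop:split} with $h=\Omega(k)$ and error $3n^{-2}$.

Altogether, we obtain a $(k\to ck,1/n)$-condenser with seed length $O(\log n)$ and at most $k/2$ output bits. It exists for all $k\geq C(k_0+\log^5n)$.

\textbf{Step 2}: We extract with error $O(1/n)$.

Apply Lemma \ref{lem:self}(ii) to the condenser of Step 1, the short extractor, and the extractor of Lemma \ref{lem:trev}(i). This gives a $(k,6/n)$-extractor with seed length $O(\log n)$ and output length $ck$.

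\textbf{Step 3}: We condense with an arbitrary error.

From now on, let $d\triangleq C\log(n/\epsilon)$ and $k_1\triangleq(k_0+d)\log^5n$. For $k\geq k_1$, run the extractor of Step 2, for entropy $k/2$, with $t\triangleq\lceil Cd/\log n\rceil$ independent seeds. Keep $\ell\triangleq\lfloor ck/t\rfloor$ bits of each output.

Lemma \ref{lem:acc} applies with $V=X$, $g=\ell$, and $\eta=\sqrt{6/n}$. Hence, for every $k\geq k_1$, there is a $(k\to ck,2^{-d})$-condenser with seed length $O(d)$ and at most $k/2$ output bits.

\textbf{Step 4}: For $k\geq k_1\log^2n$, we extract $ck$ bits with a seed of length $O(d\log^2n)$.

This is block-source extraction \cite{nz,sz}. Let $R\triangleq\lceil3\log n\rceil$. Apply the condenser of Step 3, for entropy $k/R$, with $R$ independent seeds, and call the outputs $Y_1,\dots,Y_R$. Their total length is at most $k/2$, so
\[
\rms{\delta_{ck/R}(Y_i|Y_1\cdots Y_{i-1})}\leq2^{-d},\qquad i\in[R].
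\]
Let $W_{R+1}$ be a seed of length $O(d)$. For $i=R,\dots,1$, apply Lemma \ref{lem:hash} to $Y_i$ with seed $W_{i+1}$, and append the output to $W_{i+1}$ to form $W_i$. Stop as soon as the length exceeds $ck/(2R)$. This occurs within $R$ steps, since each step multiplies the length by $4/3$.

By induction, $W_i$ is within $O(R2^{-d})$ of uniform given $Y_1,\dots,Y_{i-1}$, $E$, and the seeds of the condensers. The appended bits thus form the output of an extractor with seed length $O(Rd)$ and output length $\Omega(k/R)$. Build this extractor for entropy $k/2$, and apply it $\Theta(R)$ times with fresh seeds.

\textbf{Step 5}: We shorten the seed.

Use Lemma \ref{lem:self}(ii) with the condenser of Step 3, and with $\Ext_1$ from Lemma \ref{lem:hash}. Given an extractor $\Ext_2$ with seed length $\nu\geq Cd$, this yields an extractor with the same output length and seed length $3\nu/4+O(d)$. The required entropy is multiplied by a constant.

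Start from Step 4 with entropy $k_1\log^3n$, and repeat this operation $O(\log\log n)$ times. We obtain an extractor for entropy $k_1\log^Cn$, with seed length $O(d)$ and output length $\Omega(d\log^3n)$. This output is longer than the seed in Step 4.

Finally, use this extractor as $\Ext_1$ in Lemma \ref{lem:self}(ii), with the condenser of Step 3 and with $\Ext_2$ from Step 4. The seed length is $O(d)$ and the output length is $ck$. The error is at most $2^{-d}\log^Cn\leq\epsilon$.
\end{proof}

\subsection{Construction of the short extractor}

\begin{lem}\label{lem:rough}
Let $h\geq\log^7n$ and $h\log^Cn\leq n$. There is an explicit $(h\log^Cn\to h,\ n^{-5})$-condenser on $n$ bits with seed length $O(\log n)$ and output length at most $h\,2^{C(\log\log n)^2}$.
\end{lem}

\begin{proof}
Start from the extractor of Lemma \ref{lem:trev}(i) on $n^2$ bits, viewed as a $(4h\to2h,n^{-6})$-condenser with seed length $O(\log^3n)$. Apply Lemma \ref{lem:self}(i) repeatedly, with $B=n^2$, $d=6\log n$, and $\Ext_1$ from Lemma \ref{lem:hash}. One application has the following effects.
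\begin{itemize}
\item The seed length $\nu$ becomes $3\nu/4+O(\log n)$.
\item The input length is halved, and the required entropy is multiplied by $6$.
\item The output length and the error are multiplied by $O(\log^7n)$.
\item The output entropy decreases by $O(\log^2n)$.
\end{itemize}
After $O(\log\log n)$ applications, the seed length is $O(\log n)$, the input length is still at least $n$, and the other parameters are as stated.
\end{proof}

We now show in three passes that a polylogarithmic function is admissible.

First, $k_0(n)=n^{1/4}$ is admissible by Lemma \ref{lem:trev}(ii).

Second, apply Lemma \ref{lem:rough} with $h=2^{2C(\log\log n)^2}$, and pad the output to length $N=h^{3/2}$. We have
\[
h\geq(N^{1/4}+O(\log n))\log^CN.
\]
So Proposition \ref{prop:lift}, with the first admissible function, applies at length $N$ with error $n^{-5}$. It extracts $ch\geq\log^4n$ bits with a seed of length $O(\log n)$. The total error is at most $5n^{-5}$. Hence some function $k_0(n)=2^{O((\log\log n)^2)}$ is admissible.

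Third, apply Lemma \ref{lem:rough} with $h=\log^7n$, and pad the output to length $N=2^{\Theta((\log\log n)^2)}$. The second admissible function satisfies $k_0(N)\leq\log n$ for large $n$. So Proposition~\ref{prop:lift} again applies at length $N$ with error $n^{-5}$. Hence $k_0(n)=\log^Cn$ is admissible.

To conclude, use Proposition \ref{prop:lift} with this last function, for entropy $\alpha k$ and error $c\alpha\epsilon/2$. Apply the resulting extractor with fresh seeds until $(1-\alpha)k$ bits have been output. This takes $O(1/\alpha)$ applications, and the remaining entropy is at least $\alpha k$ before each of them. This proves Theorem \ref{th1}. \hfill$\blacksquare$

\section{Proof of Theorem \ref{th2}}\label{sec:th2}

\subsection{Construction}

Let $t\triangleq\lceil2/\alpha\rceil$, $\epsilon_0\triangleq\epsilon^2/(t+1)^3$, and $\ell_l\triangleq\lceil m_l/t\rceil$. By Theorem \ref{th1}, there is an explicit $(2\ell_l+\Delta_0,\epsilon_0)$-extractor with output length $\ell_l$ and seed length $O(\log(n/\epsilon_0))$, where $\Delta_0=O(\log(n/\epsilon_0)\log^Cn)$. We may assume that $2\ell_l+\Delta_0\leq n$. Otherwise, for $C'_\alpha$ large, the hypothesis of Theorem \ref{th2} forces $\delta\geq1/2$, and there is nothing to prove.

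Transmitter $l$ applies this extractor to $X_l$ with $t$ independent seeds. Its output $K_l$ consists of the $t$ resulting \emph{pieces}, and is truncated to $m_l$ bits at the end. Define
\[
a_l\triangleq(t+2)\ell_l+\Delta_0\leq(1+\alpha)m_l+t+2+\Delta_0 .
\]

\subsection{Analysis of the construction}

We reveal the outputs to the adversary one at a time. The next lemma involves only two nested variables, which is why no simultaneous smoothing is needed. Its spectral decomposition is in the spirit of the entropy splitting of K\"onig and Renner \cite{kr}.

\begin{lem}\label{lem:leak}
For every source $\psi$, every variable $U$, and every $h$,
\[
\rms{\delta_{h-2\log(t+2)}(U|K_l)}\leq\delta_h(U)+2\delta_{h+a_l}(UX_l)+\epsilon .
\]
\end{lem}

\begin{proof}
We drop the index $l$. Let $\phi$ be the minimizer for $\delta_{h+a}(UX)_\psi$. Its marginals satisfy $\rho_{u,x}\leq2^{-h-a}\sigma$, and we restrict $E$ to the support of $\sigma$.

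For an interval $I$, let $Q_{I,u}$ be the spectral projector of $\sigma^{-1/2}\rho_u\sigma^{-1/2}$ on $I$. Define $\phi^I\triangleq\sigma^{1/2}Q_I\sigma^{-1/2}\phi$. Its marginals satisfy $\rho_u^I\leq\rho_u$, and we have two further bounds.
\begin{itemize}
\item If $I\subseteq[0,2^{-g}]$, then $\rho^I_u\leq2^{-g}\sigma$. So $H(U)\geq g$.
\item If $I\subseteq[2^{-g},\infty)$, then
\[
\rho^I_{u,x}\leq2^{-h-a}\sigma^{1/2}Q_{I,u}\sigma^{1/2}\leq2^{g-h-a}\rho_u^I .
\]
So $H(X|U)\geq h+a-g$.
\end{itemize}
We write $\phi$ as a sum of $t+2$ such sources.

For $I=[2^{-h},\infty)$, we have $H(X|U)\geq a$. Hence $K$ is within $t\epsilon_0$ of uniform given $(U,E)$. By Lemma \ref{lem:basic}(ii),
\begin{align*}
\rms{\delta_h(U|K)_{\phi^I}}&\leq\delta_h(U)_\phi+\sqrt{t\epsilon_0}\\
&\leq\delta_h(U)_\psi+\|\psi-\phi\|+\sqrt{t\epsilon_0}.
\end{align*}

For $I=[2^{-h-(j+1)\ell},2^{-h-j\ell})$ with $0\leq j<t$, we have $H(U)\geq h+j\ell$ and $H(X|U)\geq(t-j+1)\ell+\Delta_0$. The first $t-j$ pieces are thus within $t\epsilon_0$ of uniform given $(U,E)$. The other pieces have $j\ell$ bits in total. Parts (ii) and (iii) of Lemma \ref{lem:basic} give $\rms{\delta_h(U|K)_{\phi^I}}\leq\sqrt{t\epsilon_0}$.

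For $I=[0,2^{-h-t\ell})$, we have $\delta_h(U|K)_{\phi^I}=0$ by Lemma \ref{lem:basic}(iii).

Add these bounds with Lemma \ref{lem:basic}(i), and add $\|\psi-\phi\|$ to return to $\psi$. The claim follows because $(t+1)\sqrt{t\epsilon_0}\leq\epsilon$.
\end{proof}

For $l\in\mathcal L$, let $h(\mathcal S,l)\triangleq\sum_{i\in\mathcal S}a_i+2l\log(t+2)$, and define
\[
\beta_l\triangleq\max_{\emptyset\neq\mathcal S\subseteq[l]}\rms{\delta_{h(\mathcal S,l)}(X_{\mathcal S}|K_{l+1}\cdots K_L)} .
\]
Purified distance $\delta$ from a normalized state implies distance at most $\sqrt2\delta$ between suitable purifications. For $C'_\alpha$ large, the hypothesis of the theorem therefore gives $\beta_L\leq\sqrt2\delta$.

Fix the seeds of Transmitters $l+1,\dots,L$, and add their outputs to $E$. Apply Lemma \ref{lem:leak} with $U=X_{\mathcal S}$ and $h=h(\mathcal S,l)$, for each nonempty $\mathcal S\subseteq[l-1]$. Averaging over the fixed seeds gives $\beta_{l-1}\leq3\beta_l+\epsilon$. Hence
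\[
\beta_l+\epsilon/2\leq3^{L-l}(\sqrt2\delta+\epsilon/2).
\]
Taking $\mathcal S=\{l\}$ shows that $K_l$ is within $\epsilon+4\beta_l$ of uniform given $E$, $K_{l+1},\dots,K_L$, and the seeds. By the triangle inequality, the total error is at most
\[
\sum_{l\in\mathcal L}(\epsilon+4\beta_l)\leq3^{L+1}(\delta+\epsilon).
\]
This proves Theorem \ref{th2}. \hfill$\blacksquare$

\section{Concluding remarks}\label{sec:concl}

We showed that, for extracting a constant fraction of the entropy, quantum side information increases the necessary seed length by at most a constant factor. The same holds for separated transmitters. This settles the question of seed length raised in \cite{chou} up to a constant factor in the range of our theorems, although with functions other than almost two-universal hash functions.

Three limitations remain. Our theorems do not cover min-entropies below $\log(n/\epsilon)\log^Cn$, where hashing gives a seed of length $O(k+\log(n/\epsilon))$. We lose a fraction $\alpha$ of the entropy, whereas hashing with a long seed loses only $O(\log(1/\epsilon))$ bits. Finally, the constants in the construction are very large, so a practical extractor with optimal seed length has yet to be found.

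\appendices

\section{Proof of Lemma \ref{lem:basic}}\label{app:basic}

Let $\psi_v$ be the matrix obtained by placing side by side the $\psi_x$ with $V(x)=v$, so that $\rho_v=\psi_v\psi_v^\dagger$.

(i) The map $M\mapsto MM^\dagger$ is convex in the operator order. Hence the set of sources with $H(V)\geq h$ is convex. It is also closed and contains $0$, so the point of this set nearest to $\psi$ has norm at most $\|\psi\|$. A sum of $N$ elements of the set is $N$ times their average, so it has $H(V)\geq h-2\log N$.

(ii) By Uhlmann's theorem, $\delta_h(V)$ is the Bures distance from $\rho_{VE}$ to the set of classical-quantum operators with min-entropy at least $h$. The number of columns is irrelevant, since deleting columns of $\phi_v$ decreases $\phi_v\phi_v^\dagger$. The Bures distance is a metric, it does not increase under partial traces, and its square is at most the trace-norm distance.

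If $V'$ refines $V$, then $H(V)\geq h$ implies $H(V')\geq h$. Smaller marginals are represented by matrices $\psi_vT_v$ with contractions $T_v$, and these are approximated by $\phi_vT_v$.

(iii) If $\rho_v\leq2^{-h}\sigma$, then $\sum_z\rho_{v,z}\otimes|z\rangle\langle z|\leq2^{\ell-h}\sigma\otimes u_\ell$.

(iv) For the minimizer $\phi$, we have $\|T\phi\|^2\leq2^{-h}\sum_v\Tr[\sigma T_v]\leq2^{g-h}$.

(v) If $\|\psi\|\leq\gamma$, use (i). Otherwise, $\psi/\|\psi\|$ satisfies the original entropy bounds. Multiplying its approximations by $\|\psi\|\leq1$ does not decrease their entropy.

\section{Proof of Lemma \ref{lem:flat}}\label{app:flat}

Let $\sigma_1$ and $\sigma_2$ witness the two entropy bounds. Form $\sigma$ by rounding the nonzero eigenvalues of $\sigma_1+\sigma_2+\rho_E$ up to powers of two. Then $\Tr\sigma\leq6$. We restrict $E$ to the support of $\sigma$.

Let $E_j$ be the eigenspace with eigenvalue $2^{-j}$, let $D_j$ be its dimension, and let $P_j$ be the projector onto it. Set $w_j\triangleq2^{-j}D_j$ and $\psi^j\triangleq P_j\psi/\sqrt{w_j}$, regarded as a source on $E_j$. Compress the inequalities $\rho_E\leq\sigma$ and $\rho_{v_i}\leq2^{-k_i}\sigma$ to $E_j$. This shows that $\psi^j$ is flat and that $H^\flat(V_i)\geq k_i$ for $i=1,2$. The statements on the weights are immediate.

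We first smooth within each eigenspace. Let $\lambda\triangleq2^{-h}/\gamma^2$ and $T_z^j\triangleq\mathbf 1[\rho_z^j>\lambda/D_j]$. By flatness, $\sum_zT_z^j\leq1/\lambda$. Lemma~\ref{lem:basic}(iv) gives $\|T^j\psi^j\|\leq\delta_h(Z)_{\psi^j}+\gamma$. The spaces $E_j$ are orthogonal, so $\phi\triangleq\sum_j\sqrt{w_j}(1-T^j)\psi^j$ satisfies $\|\phi\|\leq1$ and
\begin{equation}\label{eq:f1}
\|\psi-\phi\|\leq\Big(\sum_jw_j\delta_h(Z)^2_{\psi^j}\Big)^{1/2}+\sqrt6\gamma .
\end{equation}

We next control the coherence between eigenspaces. Fix a value $z$, and let $M_j\triangleq2^{j/2}P_j\phi_z$. Then $\|M_j\|_\infty^2\leq\lambda$. With $\mu\triangleq\lambda/\gamma^2$, define
\[
G_j\triangleq\Big(1+\mu^{-1}\sum_{i\leq j}M_i^\dagger M_i\Big)^{-1},\quad\phi_z'\triangleq\sum_jP_j\phi_zG_j .
\]
For positive definite $A$ and $A'$, we have $A'^{-1}(A'-A)A'^{-1}\leq A^{-1}-A'^{-1}$. Indeed, the difference equals $(A^{-1}-A'^{-1})A(A^{-1}-A'^{-1})$. Therefore
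\[
\phi_z'^\dagger\sigma^{-1}\phi_z'=\sum_jG_jM_j^\dagger M_jG_j\leq\mu\sum_j(G_{j-1}-G_j)\leq\mu .
\]
Thus $\phi_z'\phi_z'^\dagger\leq\mu\sigma$, and $H(Z)_{\phi'}\geq h-4\log(1/\gamma)-3$.

Moreover,
\begin{align*}
\|P_j\phi_z(1-G_j)\|_2^2&\leq\lambda2^{-j}\Tr(1-G_j)\\
&\leq\gamma^2\sum_{i\leq j}2^{i-j}\|P_i\phi_z\|_2^2 .
\end{align*}
Summing over $j$ and $z$ gives $\|\phi-\phi'\|\leq\sqrt2\gamma$. The lemma follows from \eqref{eq:f1}, since $\sqrt6+\sqrt2\leq4$.

\section{Proof of Lemma \ref{lem:acc}}\label{app:acc}

Suppose first that the source is flat and that $H^\flat(V)\geq k$. We decompose it along a binary tree of depth $t$, whose edges are called successes and failures. A part $\omega$ at depth $i$ depends only on the first $i$ seeds. If it was reached after $j$ successes, it will satisfy
\begin{equation}\label{eq:inv}
H^\flat(Z_1\cdots Z_i)\geq jg/2,\qquad H^\flat(VZ_1\cdots Z_i)\geq k .
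\end{equation}
This holds at the root.

Given $\omega$, let $Q$ be the spectral projector of its marginals for $Z_1\cdots Z_{i+1}$ on the eigenvalues above $2^{-(j+1)g/2}/D$. The success is $(1-Q)\omega$ and the failure is $Q\omega$. Both satisfy \eqref{eq:inv} at depth $i+1$.

By the first bound in \eqref{eq:inv}, $\sum_{z_{i+1}}Q_{z_1\cdots z_{i+1}}\leq2^{g/2}$ for all $z_1,\dots,z_i$. By the second, $H(V|Z_1\cdots Z_i)\geq k-t\ell\geq3k/4$.

Suppose that $\|\omega\|\geq2^{-k/8}$. Then the hypothesis applies to $\omega/\|\omega\|$, with $Z_1,\dots,Z_i$ added to the side information. Lemma~\ref{lem:basic}(iv) gives $\rms{\|Q\omega\|}\leq(\eta+2^{-g/4})\|\omega\|$, where the average is over the seed of $Z_{i+1}$. So in all cases
\[
\rms{\|Q\omega\|}\leq2\eta\|\omega\|+2^{-k/8}.
\]

Since $k/8\geq tg/2$, a leaf $\omega$ with at least $t/2$ failures satisfies
\[
\rms{\|\omega\|}\leq(2\eta)^{t/2}+2\cdot2^{-k/8}\leq3(2\eta)^{t/2}.
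\]
These leaves contribute at most $3(8\eta)^{t/2}\leq3\eta^{t/4}$ in total. By Lemma \ref{lem:basic}(i), the sum of the other leaves has $H(Z_1\cdots Z_t)\geq tg/4-2t$.

For a general source, apply \eqref{eq:flat} with $\gamma=\eta^{t/4}$. The error is at most $(3\sqrt6+4)\eta^{t/4}\leq12\eta^{t/4}$. The entropy is at least $tg/4-2t-t\log(1/\eta)-3\geq tg/8$.

\section{Proof of Lemma \ref{lem:merge}}\label{app:merge}

Let $T\triangleq2^{r+4}$, $s\triangleq\lceil C_1d/2^r\rceil$, and $q\triangleq2^s$, with $C_1$ a large constant. The assumptions ensure that $q\geq T^2$ and $m\geq32Ts$.

For $a\in\{0,1\}^r$, regard the string $\bigoplus_ja_jV_j$ as a polynomial $f_a$ of degree less than $T$, with coefficients in $\mathbb F_q^{\lceil m/(Ts)\rceil}$. Draw independent points $\zeta_a\in\mathbb F_q$, and output $G\triangleq(f_a(\zeta_a))_a$. The seed has $2^rs=O(d)$ bits. The output has at most $2^r\cdot2m/T=m/8$ bits.

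Suppose that $H(V_i)\geq m$. Group the indices into $t\triangleq2^{r-1}$ pairs $\{a,a'\}$ that differ only in coordinate $i$. For one pair, let $Z\triangleq(f_a(\zeta_a),f_{a'}(\zeta_{a'}))$. We verify the hypothesis of Lemma \ref{lem:acc} for $Z$, with $V=V_i$ and $k=m$.

Consider a flat source $\psi$ with $H^\flat(V_i)\geq m/2$. Let $g'\triangleq m/(8T)$ and $Q_z\triangleq\mathbf 1[\rho_z>2^{-g'}/D]$. Then $\sum_zQ_z\leq2^{g'}$ and $\delta_{g'}(Z)\leq\|Q\psi\|$. Let $A\triangleq\mathbb EQ$ and $\theta\triangleq\langle\psi,A\psi\rangle=\rms{\|Q\psi\|}^2$.

Let $M$ be the product of the projectors $Q$ for $2T$ independent choices of the seed of $Z$. As in Unruh's rewinding lemma \cite{unruh}, Jensen's inequality gives
\[
\mathbb E\|M\psi\|^2\geq\langle\psi,A^{2T}\psi\rangle^2\geq\theta^{4T}.
\]

On the other hand, $2T$ uniform points of $\mathbb F_q$ include $T$ distinct ones, except with probability at most $(4T/q)^T$. If this occurs for both $a$ and $a'$, the $2T$ values of $Z$ determine $f_a$ and $f_{a'}$, and hence $V_i$. Their joint marginals are then at most $2^{-m/2}/D$. The sum of $M^\dagger M$ over all tuples of values is at most $2^{2Tg'}=2^{m/4}$. So $\|M\psi\|^2\leq2^{-m/4}$ in this case.

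We conclude that
\[
\theta^{4T}\leq2(4T/q)^T+2^{-m/4}\leq3(4T/q)^T,
\]
and thus $\sqrt\theta\leq2q^{-1/16}$. Apply \eqref{eq:flat} with $\gamma=q^{-1/16}$. For every source with $H(V_i)\geq m/2$, we obtain
\[
\rms{\delta_{m/(16T)}(Z)}\leq9q^{-1/16}\leq q^{-1/32}.
\]
Lemma \ref{lem:acc} now applies with $g=m/(16T)$ and $\eta=q^{-1/32}$. It gives entropy $tg/8=m/4096$ and error $12\cdot2^{-2^rs/256}\leq2^{-d}$.

\section{Supporting lemmas}\label{app:known}

The following results are stated in the references for normalized states. They extend to subnormalized states at the cost of one bit of entropy. To see this, complete the state with a part in which $X$ is uniform and $E$ lies in a new orthogonal dimension.

\begin{lem}[Almost two-universal hashing \cite{tssr}]\label{lem:hash}
For $k\geq m+C\log(1/\epsilon)$, there is an explicit $(k,\epsilon)$-extractor on $n$ bits with output length $m$ and seed length $2m+O(\log(n/\epsilon))$. In particular, for $\nu\geq C\log(n/\epsilon)$, there is an explicit $(\nu,\epsilon)$-extractor with seed length $\nu$ and output length $\nu/3$.
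\end{lem}

\begin{lem}[{Trevisan's extractor \cite[Sec.~5]{dpvr}}]\label{lem:trev}
There are explicit extractors on $n$ bits with the following parameters.
\begin{enumerate}[(i)]
\item For $k\geq C\log(n/\epsilon)$, a $(k,\epsilon)$-extractor with output length $k/2$ and seed length $O(\log^2(n/\epsilon)\log n)$.
\item For large $n$, an $(n^{1/4},n^{-4})$-extractor with output length $n^{1/8}$ and seed length $O(\log n)$.
\end{enumerate}
\end{lem}

\end{document}
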